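\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Si}{\Sigma}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\oS}{\Sigma^{\circ}}
\newcommand{\ka}{\kappa}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
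\numberwithin{equation}{section}

\begin{document}

\title[Stable minimal surfaces with fixed boundary]{The Bernstein problem and curvature estimates for stable minimal surfaces with fixed boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete embedded stable minimal surfaces of finite topology in $\R^3$ whose boundary is a straight line, with no assumption on area growth. Apart from the half-plane, they are the halves of Thomsen's surfaces, a one-parameter family which joins the half-helicoid to half of Enneper's surface, and all of them minimize area. The case of quadratic area growth was conjectured by White and proved by P\'erez. We also prove a curvature estimate up to a fixed boundary for immersed stable minimal surfaces in $3$-manifolds, with no bound on area or topology. The curvature is bounded as soon as the turning of the tangent plane along short boundary arcs stays a definite amount below $2\pi$, and the constant $2\pi$ is sharp.
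\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{S:intro}

Let $M$ be a Riemannian $3$-manifold and let $\Si$ be a minimal surface in $M$ with boundary. Two boundary conditions are natural for the area functional. A part of $\partial\Si$ is \emph{free} if it may slide on a given constraint surface $N$, and it is \emph{fixed} if it is a given curve $\Gamma$, as in Plateau's problem. The surface is \emph{stable} if its second variation is non-negative under the admissible deformations. This paper has two aims. The first is to classify the complete embedded stable surfaces in $\R^3$ whose fixed boundary is a straight line (Theorem \ref{T:main}). The second is to decide when a stable surface satisfies a curvature estimate up to a fixed boundary (Theorem \ref{T:estimate}), and to describe what is seen when the estimate fails (Theorem \ref{T:models}).

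Schoen's interior curvature estimate \cite{Sc83} needs no bound on area or topology. It is equivalent to the stable Bernstein theorem: a complete two-sided stable minimal surface in $\R^3$ is a plane \cite{dCP79, FCS80, Po81}. Guang, Li and Zhou \cite{GLZ} carried the estimate up to a free boundary for embedded surfaces, and in higher dimensions under an area bound. Their argument uses that a stable surface with free boundary on a plane reflects to a stable surface without boundary. Estimates for immersed surfaces, which also allow other contact angles, were later obtained in \cite{HS23, LZZ25}. The stable Bernstein theorem itself is now known up to $\R^7$ (see \cite{HLW26} and the references there).

At a fixed boundary this picture breaks down. Reflection in a line does not preserve stability, and the Bernstein theorem is false. White \cite{Wh96} proved that half of Enneper's surface,
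\begin{equation}
\label{E:enneper}
\cE:\quad (a,b)\mapsto \Big(b+\tfrac13b^3-a^2b,\ 2ab,\ a+\tfrac13a^3-ab^2\Big),\qquad b\geq0,
\end{equation}
minimizes area. He conjectured that $\cE$ and the half-plane are the only area-minimizing surfaces with quadratic area growth bounded by a line. P\'erez \cite{Pe07} proved this, more generally for properly embedded stable surfaces. But a blow-up sequence without an area bound need not have quadratic area growth, and the half-helicoid shows that further surfaces then appear. As far as we know, no classification without a growth condition has been available.

It turns out that the half-helicoid is not the only additional surface. For $0\leq\ka<1$ let
\begin{equation}
\label{E:thomsen}
\cT_\ka:\quad (a,b)\mapsto\Big(\cos a\sinh b+\ka b,\ \sqrt{1-\ka^2}\,\sin a\sinh b,\ a+\ka\sin a\cosh b\Big),
\end{equation}
again for $b\geq0$. These are halves of the classical surfaces of Thomsen \cite{Th23}. The surface $\cT_0$ is the half-helicoid, and $\cE$ is a rescaled limit of $\cT_\ka$ as $\ka\to1$.

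For an arc $\gamma$ of the fixed boundary, with unit tangent $T$ and inward unit conormal $\eta$, we define the \emph{twist}
\[
\Tw(\gamma):=\int_\gamma|A^\Si(T,\eta)|\,ds .
\]
It is the total angle through which the tangent plane of $\Si$ turns around $\gamma$. The twist of $\partial\cE$ is $2\pi$, and that of $\partial\cT_\ka$ is infinite.

\begin{theorem}
\label{T:main}
Let $\Si$ be a connected, complete, two-sided stable minimal surface in $\R^3$ whose boundary is a straight line. Suppose that $\Si$ is embedded, or more generally immersed without transverse self-intersections, and that one of the following holds:
\begin{itemize}
\item[(i)] $\Si$ has finite topology;
\item[(ii)] $\Si$ has finite genus and bounded curvature;
\item[(iii)] $\Tw(\partial\Si)<\infty$;
\item[(iv)] $\Si$ has quadratic area growth.
\end{itemize}
Then, up to a similarity, $\Si$ is a half-plane, or $\cE$, or $\cT_\ka$ for a unique $\ka\in[0,1)$. Conversely, all of these surfaces are properly embedded, stable and area-minimizing.
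\end{theorem}

Case (iv) is P\'erez's theorem, for which we obtain a different proof. Case (i) is the main one. It assumes neither properness nor any bound on area or curvature, and it may be compared with the uniqueness of the helicoid among properly embedded minimal disks \cite{MR05}. It shows in particular that, for embedded surfaces of finite topology bounded by a line, stability implies area minimization.

All the non-flat surfaces above have twist at least $2\pi$. Our second result says that such twisting is the only obstruction to a curvature estimate, even for immersed surfaces of arbitrary topology. We allow a free boundary as well. Let $N\subset M$ be a properly embedded surface and $\Gamma\subset M$ a properly embedded curve disjoint from $N$, both smooth and possibly empty. Given an open set $U\subset\subset M$, put $d(x):=\min\{1,\dist_M(x,M\setminus U)\}$. Admissible surfaces are defined in Definition \ref{D:admissible}.

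\begin{theorem}
\label{T:estimate}
Let $\varepsilon>0$, and let $\Si$ be an immersed two-sided stable minimal surface which is admissible for $(U,N,\Gamma)$. Suppose that
\[
\Tw(\gamma)\leq2\pi-\varepsilon
\]
for every arc $\gamma$ of the fixed boundary in $U$ of length at most $\varepsilon$. Then
\[
|A^\Si|(x)\leq\frac{C}{d(x)}\qquad\text{for all }x\in\Si\cap U,
\]
where $C$ depends only on $M$, $N$, $\Gamma$, $U$ and $\varepsilon$.
\end{theorem}

The constant $2\pi$ is sharp: small multiples of $\cE$ have twist less than $2\pi$ on every bounded arc and arbitrarily large curvature at the origin. When $\Gamma=\emptyset$ the theorem is the known free boundary estimate. For embedded surfaces of bounded genus we can also identify every way in which the estimate fails.

\begin{theorem}
\label{T:models}
Let $\Si_j$ be embedded two-sided stable minimal surfaces of uniformly bounded genus which are admissible for $(U,N,\Gamma)$. Let $x_j\in\Si_j$ maximize $d\,|A^{\Si_j}|$, and suppose that the maxima tend to infinity. Then, after rescaling by $|A^{\Si_j}|(x_j)$, a subsequence of the pointed surfaces $(\Si_j,x_j)$ converges smoothly to a surface similar to $\cE$ or to some $\cT_\ka$.
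\end{theorem}

The proof of Theorem \ref{T:main} has three parts. We first show that the surface obtained by reflecting $\Si$ in its boundary is parabolic. It is known that stability gives parabolicity at a definite distance from the boundary (see \cite{FC85, MPR08}). The difficulty is that the curvature may be unbounded along the boundary. We deal with it by showing that the logarithm of the distance to the boundary is subharmonic up to a measure of finite mass. Second, a Liouville argument in the manner of \cite{FCS80, BCN97} shows that $\Si$ is transverse to the direction of its boundary line. We then prove that $\Si$ is a graph over a sector in the universal cover of the punctured plane. This step adapts ideas of Jenkins and Serrin \cite{JS66} and of Hauswirth, Rosenberg and Spruck \cite{HRS08}. Third, if the sector is wider than $2\pi$, embeddedness makes the vertical separation between consecutive turns positive. An inequality used by Collin and Krust \cite{CK91} forces the separation to be constant, and the Weierstrass representation finishes the proof. The blow-up scheme for Theorems \ref{T:estimate} and \ref{T:models} is that of \cite{GLZ}.

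\begin{remark}
Hypotheses (i)--(iv) are used only to prove parabolicity. We have not been able to remove them. In particular, we do not know whether there is an area-minimizing surface of infinite genus bounded by a line.
\end{remark}

\begin{conjecture}
Theorem \ref{T:main} is true without the hypotheses {\rm(i)--(iv)}.
\end{conjecture}

The paper is organized as follows. Section \ref{S:definitions} contains the definitions, the known results that we use, and the properties of the surfaces $\cT_\ka$. In section \ref{S:conformal} we determine the conformal type and prove a Bernstein theorem for immersed surfaces with twist less than $2\pi$. In section \ref{S:graph} we establish the graphical structure, and in section \ref{S:proof} we complete the classification. The curvature estimates are proved in section \ref{S:estimates}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable minimal surfaces with fixed boundary}
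\label{S:definitions}

In this section, we fix the terminology, collect some classical results, and verify the converse part of Theorem \ref{T:main}. All immersions are smooth up to the boundary. The letters $c$ and $C$ denote positive constants which may change from line to line.

\begin{definition}
\label{D:admissible}
A compact immersed minimal surface $\Si$ in $M$ is \emph{admissible for $(U,N,\Gamma)$} if the part of $\partial\Si$ lying in $U$ is the disjoint union of a \emph{free boundary} $\partial_N\Si$, along which $\Si$ meets $N$ orthogonally, and a \emph{fixed boundary}, which is mapped diffeomorphically onto $\Gamma\cap U$. If $\Si$ is two-sided with unit normal $\nu$, it is \emph{stable} when
\[
\int_\Si\big(|A^\Si|^2+\Ric(\nu,\nu)\big)f^2+\int_{\partial_N\Si}A^N(\nu,\nu)f^2\leq\int_\Si|\nabla f|^2
\]
for every Lipschitz function $f$ which vanishes on the fixed boundary and outside $U$. Here $A^N$ is the second fundamental form of $N$, with the sign for which it is positive when $\Si$ meets a convex $N$ from the inside.
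\end{definition}

Let $L$ be the $x_3$-axis in $\R^3$.

\begin{definition}
\label{D:line}
A \emph{stable surface bounded by $L$} is a two-sided minimal immersion $X:\Si\to\R^3$ of a connected surface with boundary such that $\Si$ is a complete metric space, $X$ maps $\partial\Si$ diffeomorphically onto $L$, and
\begin{equation}
\label{E:stability}
Q(f):=\int_\Si|\nabla f|^2-|A|^2f^2\geq0
\end{equation}
for every compactly supported Lipschitz function $f$ which vanishes on $\partial\Si$. It has \emph{no transverse self-intersections} if any two interior points with the same image have the same tangent plane.
\end{definition}

We write $\oS$ for the interior of $\Si$, $g$ for the induced metric, $K=-\frac12|A|^2$ for its curvature, and $B(p,\varrho)$ for intrinsic balls. By the Schwarz reflection principle, $X$ extends to a complete minimal immersion of the double $\hS$ of $\Si$. The reflection $\iota$ of $\hS$ is an isometry whose fixed point set is $\partial\Si$, which we identify with $L$. The function $\nu_3=\langle\nu,e_3\rangle$ satisfies
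\[
\Delta\nu_3+|A|^2\nu_3=0,\qquad \nu_3\circ\iota=-\nu_3 .
\]
We will use the following known facts.

\smallskip
\noindent(F1) There is a universal constant $C$ with $|A|(p)\leq C/\dist_\Si(p,\partial\Si)$ \cite{Sc83}. There is a positive function $\psi$ on $\oS$ with $\Delta\psi+|A|^2\psi=0$ \cite{FCS80}.

\smallskip
\noindent(F2) A complete two-sided stable minimal surface in $\R^3$ with compact boundary is conformally a compact surface with boundary, minus finitely many interior points (\cite{FC85}, see also \cite{MPR08}).

\smallskip
\noindent(F3) A Riemann surface is \emph{parabolic} if its bounded subharmonic functions are constant. Equivalently, there are compactly supported Lipschitz functions $\chi_j$, equal to $1$ on any given compact set for large $j$, with $\int|\nabla\chi_j|^2\to0$. A compact surface minus a closed countable set is parabolic. So is a complete surface with $\int^\infty R\,dR/\Area B(p,R)=\infty$ (see \cite{Gr99}).

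\smallskip
\noindent(F4) Let $G$ be the meromorphic Gauss map of $\hS$, normalized so that $|G|<1$ exactly where $\nu_3>0$, and let $dh=dx_3+i*dx_3$. If $G$ is not constant, then up to an isometry of $\R^3$
\begin{equation}
\label{E:weierstrass}
X=\re\int\Big(\tfrac12(G^{-1}-G),\ \tfrac i2(G^{-1}+G),\ 1\Big)\,dh,
\end{equation}
and the line element is $\frac12(|G|+|G|^{-1})|dh|$. The zeros of $dh$ are the zeros and poles of $G$, with the same orders. Moreover, let $f$ be holomorphic and nowhere zero on $\{|z|>R\}$. If $\int|f||dz|=\infty$ along every path tending to $\infty$, then $f$ has at most a pole at $\infty$ \cite[Lemma 9.6]{Os86}.

\smallskip
\noindent(F5) Consider pointed minimal immersions into manifolds converging smoothly to $\R^3$, with $|A|\leq2$ on compact intrinsic balls whose radii tend to infinity. Suppose that in these balls the boundary is either fixed on curves converging smoothly to a line, or free on surfaces converging smoothly to a plane. Then a subsequence converges smoothly, as pointed immersions, to a complete connected minimal surface. Its boundary, if any, satisfies the corresponding condition. This follows by writing the surfaces locally as graphs and applying Schauder estimates (compare \cite[\S6]{GLZ}). No area bound is needed, since only intrinsic balls are followed. Two-sidedness and stability pass to the limit.

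\smallskip
Along $L$ the vectors $\eta$ and $\nu$ are horizontal. Hence $|G|=1$ and $dh$ is real there. Writing $\eta=(\cos\theta,\sin\theta,0)$, we have along $L$
\begin{equation}
\label{E:twist}
|A(T,\eta)|\,ds=|d\theta|=|d\arg G| .
\end{equation}

\begin{proposition}
\label{P:examples}
Each $\cT_\ka$ is a properly embedded, stable, area-minimizing surface bounded by $L$. No two of them are similar.
\end{proposition}

\begin{proof}
The map $X$ in \eqref{E:thomsen} is harmonic. A direct computation gives $\langle X_a,X_b\rangle=0$ and $|X_a|=|X_b|=\cosh b+\ka\cos a\geq1-\ka$. So $X$ is a complete minimal immersion, and it maps $\{b=0\}$ diffeomorphically onto $L$.

The Jacobian of $(x_1,x_2)$ has absolute value
\[
\sqrt{1-\ka^2}\,\sinh b\,(\cosh b+\ka\cos a).
\]
Thus $\nu_3\neq0$ in the interior, which implies stability. For fixed $b>0$ the point $(x_1,x_2)$ runs once around an ellipse as $a$ increases by $2\pi$. This ellipse encloses the origin, because $\ka b<\sinh b$. It shrinks to the origin as $b\to0$ and leaves every compact set as $b\to\infty$. Hence $(x_1,x_2)$ is a proper local diffeomorphism of degree one from $(\R/2\pi\mathbb Z)\times(0,\infty)$ to $\R^2\setminus\{0\}$, and so it is a diffeomorphism. Since $X(a+2\pi,b)=X(a,b)+2\pi e_3$, the surface is properly embedded, and its vertical translates foliate $\R^3\setminus L$.

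The unit normal field $Z$ of this foliation is bounded and divergence-free on $\R^3\setminus L$. It is therefore divergence-free on $\R^3$ in the sense of distributions. Its mollifications $Z_\delta$ are divergence-free, satisfy $|Z_\delta|\leq1$, and converge to $Z$ off $L$. Let $\Omega\subset\cT_\ka$ be a compact smooth domain and $S$ an integral current with the same boundary. The flux of $Z_\delta$ through $\Omega$ equals its flux through $S$, which is at most the mass of $S$. Letting $\delta\to0$ shows that $\Omega$ minimizes area. Finally, $|\nu_3|\to\sqrt{1-\ka^2}$ as $b\to\infty$, which determines $\ka$.
\end{proof}

The half-plane clearly has these properties, and for $\cE$ they are due to White \cite{Wh96}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conformal type}
\label{S:conformal}

In this section, $\Si$ is a stable surface bounded by $L$. We make no embeddedness assumption.

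\begin{theorem}
\label{T:parabolic}
If $\Si$ satisfies one of the hypotheses {\rm(i)--(iv)} of Theorem \ref{T:main}, then $\hS$ is parabolic.
\end{theorem}

Case (iv) is contained in (F3). For cases (i) and (ii) we need holomorphic disks of a definite size. Let $\mathbb D\subset\C$ be the unit disk.

\begin{lemma}
\label{L:disks}
If $|A|\leq C_0/\varrho$ on $B(p,\varrho)\subset\hS$, then there is a holomorphic map $f:\mathbb D\to B(p,\varrho)$ with $f(0)=p$ and $|f'(0)|_g\geq c\varrho$, where $c$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $e$ be a unit tangent vector at $p$ and let $x=\langle X,e\rangle$. On a ball $B(p,c_1\varrho)$ we have $\frac12\leq|\nabla x|\leq1$. The metric $|\nabla x|^2g$ is flat there, since it is the squared modulus of the holomorphic form $dx+i*dx$. Its exponential map at $p$ is defined and conformal on the disk of radius $c_1\varrho/2$.
\end{proof}

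\begin{proof}[Proof of Theorem \ref{T:parabolic} in cases {\rm(i)} and {\rm(ii)}]
We argue by contradiction in three steps. If the theorem fails, then $\hS$ has an arc of ideal boundary. Near this arc we construct a length scale $t$ whose logarithm is almost subharmonic. From $t$ we obtain a superharmonic function which is infinite along the arc.

\vspace{0.5em}
{\bf Step 1:} \textit{Reduction to an annulus.}

The surface $\Si$ is exhausted by compact connected subsurfaces which meet $\partial\Si$ in a single arc. Doubling such a subsurface along this arc doubles its genus. Hence $\hS$ has finite genus.

Every closed subdomain of $\hS$ with compact boundary which is disjoint from $L$ lies in a copy of $\oS$. By (F2) it has finitely many ends, all of which are punctures. Fill in all the punctures that arise in this way. We get a Riemann surface $S=\hS\cup P$ of finite genus, in which $P$ is closed and discrete. Every end of $S$ contains one of the two tails of $L$. So $S$ has at most two ends, and they are annular and invariant under $\iota$. If they are conformally punctured disks, then $\hS$ is parabolic by (F3).

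Otherwise one end has an invariant neighborhood
\[
\mathcal A=\{1<|z|<R\},\qquad R<\infty,\qquad \iota(z)=\bar z,
\]
with the end at $|z|=R$. The upper half of $\mathcal A\setminus P$ lies in a copy of $\oS$. In case (i) the set $P$ is finite, and we choose $\mathcal A$ disjoint from it. Write $g=e^{2v}|dz|^2$. In the rest of this proof $\Delta$ is the Euclidean Laplacian, so that
\begin{equation}
\label{E:gauss}
\Delta v=\tfrac12|A|^2e^{2v}\geq0\qquad\text{on }\mathcal A\setminus P .
\end{equation}
Choose $1<r_1<r_2<r_3<R$ such that $\{r_1\leq|z|\leq r_3\}$ contains no point of $P$. Let
\[
V=\{z:\ |z|<R,\ |z-iR|<\delta\},\qquad 0<\delta<\min\{R-r_3,\,R/2\}.
\]

\vspace{0.5em}
{\bf Step 2:} \textit{The length scale.}

We claim that there is a smooth positive function $t$ on $V$ with the following properties:
\begin{itemize}
\item[(a)] for $z\in V\setminus P$, the ball $B(z,c\,t(z))$ lies in $\mathcal A$, and $|A|\leq C/t(z)$ on it;
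\item[(b)] $\Delta\log t\geq-m$ on $V$, where $m\geq0$ is a smooth function with finite integral over $V$.
\end{itemize}
In case (ii) we take $t=1$ and $m=0$. Now consider case (i).

We first replace the topology by a disk. Take $n>0$ so large that the maximum of $v+n\log|z|$ on $\{|z|=r_1\}$ is smaller than its minimum on $\{|z|=r_2\}$. Let $F$ be a smooth, convex, non-decreasing function on $\R$ which is constant up to slightly beyond that maximum, and is the identity from slightly below that minimum. Put $v_1=F(v+n\log|z|)$ on $\{r_1\leq|z|\leq r_2\}$. Extend $v_1$ by a constant on $\{|z|\leq r_1\}$ and by $v+n\log|z|$ on $\{r_2\leq|z|<R\}$. Then $v_1$ is smooth, subharmonic and invariant under $z\mapsto\bar z$. So $g_1=e^{2v_1}|dz|^2$ is a complete metric of non-positive curvature on $\{|z|<R\}$, for which the real diameter is a geodesic. Moreover $g\leq g_1\leq R^{2n}g$ on $\{|z|\geq r_2\}$.

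By the Cartan--Hadamard theorem, Fermi coordinates $(s,t)\in\R\times[0,\infty)$ along the diameter cover the upper half-disk. In these coordinates
\[
g_1=dt^2+J^2ds^2,\qquad J(s,0)=1,\quad J_t(s,0)=0,\quad J_{tt}\geq0 .
\]
This defines $t$. A path which starts at $z\in V$ and leaves the upper half of $\{r_2<|z|<R\}$ does so through the real axis or through the circle $\{|z|=r_2\}$. Up to that moment its $g_1$-length is at least $t(z)$ in the first case, and at least $\max\{c,\,t(z)-C\}$ in the second. So its $g$-length is at least $c\,t(z)$. Property (a) now follows from (F1), after decreasing $c$.

The convexity of $J$ in $t$ gives $J\geq1$ and $J-tJ_t\leq1$. Hence
\[
(\Delta_{g_1}\log t)\,dA_{g_1}=\frac{tJ_t-J}{t^2}\,ds\,dt\geq-\frac{ds\,dt}{t^2}.
\]
The left side is conformally invariant. So it remains to show that the measure $t^{-2}ds\,dt$ is finite on $V$. Let $T(s)\in(0,\infty]$ be the infimum of the $t$ for which $(s,t)\in V$. The function $y=\im z$ vanishes for $t=0$ and exceeds $R/2$ on $V$. Thus, whenever $T(s)<\infty$,
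\[
\frac{R^2}{4}\leq T(s)\int_0^{T(s)}y_t^2\,dt\leq T(s)\int_0^\infty|\nabla y|_{g_1}^2\,J\,dt .
\]
The Dirichlet integral of $y$ over the half-disk is $\pi R^2/2$. Therefore
\[
\int_V\frac{ds\,dt}{t^2}\leq\int_{\R}\frac{ds}{T(s)}\leq\frac4{R^2}\cdot\frac{\pi R^2}{2}=2\pi ,
\]
which proves (b).

\vspace{0.5em}
{\bf Step 3:} \textit{The contradiction.}

By (a) and Lemma \ref{L:disks}, through each $z\in V\setminus P$ there is a holomorphic disk $f:\mathbb D\to\{|z|<R\}$ with $e^{v(z)}|f'(0)|\geq c\,t(z)$. The Schwarz--Pick lemma gives $|f'(0)|\leq2(R-|z|)$. So
\begin{equation}
\label{E:koebe}
v-\log t\geq-\log(R-|z|)-C\qquad\text{on }V\setminus P .
\end{equation}
The function $\psi$ from (F1) is positive and superharmonic on $V\setminus P$, so it extends superharmonically across $P$. Comparing it with a Green function of $V$ gives
\begin{equation}
\label{E:hopf}
\psi\geq c\,(R-|z|)\qquad\text{on }V':=V\cap\{|z-iR|<\delta/2\}.
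\end{equation}
Also $\Delta\log\psi\leq-|A|^2e^{2v}=-2\Delta v$ by \eqref{E:gauss}. Since $m$ has finite integral, its Green potential on $V$ is a finite function $H\geq0$ with $\Delta H=-m$. Hence
\[
W:=v+\tfrac12\log\psi-\log t+H
\]
is superharmonic on $V\setminus P$. By \eqref{E:koebe} and \eqref{E:hopf},
\[
W\geq-\tfrac12\log(R-|z|)-C\qquad\text{on }V'\setminus P .
\]
So $W$ is bounded below on $V'\setminus P$, extends superharmonically to $V'$, and tends to $+\infty$ at the arc $\partial V'\cap\{|z|=R\}$. Let $\omega>0$ be the harmonic measure of this arc in $V'$. The minimum principle gives $W\geq k\omega-C$ for every $k>0$, with $C$ independent of $k$. This is impossible.
\end{proof}

For case (iii) we begin with a weak form of Theorem \ref{T:estimate}.

\begin{lemma}
\label{L:small}
There are universal constants $\varepsilon_0,C_0>0$ with the following property. If the arc of $\partial\Si$ of length $2\varrho$ centered at $q$ has twist at most $\varepsilon_0$, then $|A|\leq C_0/\varrho$ on $B(q,\varrho/2)$.
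\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\Si_j,q_j,\varrho_j)$ with $\varepsilon_0=1/j$ and $C_0=j$. Let $p_j$ maximize $|A|(p)\,(\varrho_j-\dist(p,q_j))$ on the closure of $B(q_j,\varrho_j)$. Rescale so that $|A|(p_j)=1$. Then $|A|\leq2$ on $B(p_j,j/4)$, and by (F1) the distance from $p_j$ to the boundary is bounded. Since $x_3$ is $1$-Lipschitz, all boundary points of $B(q_j,\varrho_j)$ lie on the given arc. By (F5) we obtain a non-flat limit bounded by a line, along which $\nu$ is constant. The Gauss map of its double is meromorphic and constant along a curve, hence constant. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:parabolic} in case {\rm(iii)}]
On $\hS$ let $\rho$ be the distance from the origin $o\in L$, and let $t$ be the distance from $L$. Note that $\rho=|x_3|$ on $L$. Far enough out, each tail of $L$ has twist at most $\varepsilon_0$. So Lemma \ref{L:small} gives $|A|\leq C/\rho(q)$ on $B(q,\rho(q)/4)$ for all $q\in L$ with $\rho(q)$ large. Using this where $t\leq\rho/10$, and (F1) elsewhere, we get
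\begin{equation}
\label{E:decay}
|A|\leq\frac{C}{1+\rho}\qquad\text{on }\hS .
\end{equation}
Let $\xi=\min\{1,\,10t/(1+\rho)\}$ and $\mathcal N=\{\xi<1\}$. The set $\mathcal N\cap\{2^j\leq1+\rho\leq2^{j+1}\}$ is covered by a bounded number of balls of radius $\frac25 2^j$ centered on $L$, on which $1+\rho\geq\frac15 2^j$. By \eqref{E:decay} and volume comparison, its area is at most $C4^j$. Write $B_R=B(o,R)$. Since $|K|+|\nabla\xi|^2\leq C(1+\rho)^{-2}$, for $R\geq2$ we have
\[
\int_{\mathcal N\cap B_R}\big(|K|+|\nabla\xi|^2\big)\leq C\log R .
\]
The function $f=(R-\rho)_+\xi$ vanishes on $L$. Applying \eqref{E:stability} on both halves of $\hS$ gives
\[
2\int|K|f^2\leq\int|\nabla f|^2\leq2\Area B_R+2R^2\int_{B_R}|\nabla\xi|^2,
\]
and therefore
\begin{equation}
\label{E:total}
\int_{\hS}|K|(R-\rho)_+^2\leq\Area B_R+CR^2\log R .
\end{equation}

We now use the area estimate of \cite{Po81, CM02}. Along a geodesic from $o$, the Jacobian $J$ of polar coordinates satisfies $J''=|K|J$, $J(0)=0$ and $J'(0)=1$. Let $T$ be the smaller of $R$ and the cut time. Then
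\[
\int_0^TJ\,d\rho=\frac{T^2}2+\frac12\int_0^T(T-\rho)^2|K|J\,d\rho\leq\frac{R^2}2+\frac12\int_0^T(R-\rho)^2|K|J\,d\rho .
\]
Integrating over all directions and using \eqref{E:total}, we obtain
\[
\Area B_R\leq\pi R^2+\tfrac12\Area B_R+CR^2\log R .
\]
Thus $\Area B_R\leq CR^2\log R$, and $\hS$ is parabolic by (F3).
\end{proof}

\begin{proposition}
\label{P:sign}
If $\hS$ is parabolic, then either $\Si$ is a half-plane, or $\nu_3>0$ on $\oS$ for one of the two choices of $\nu$.
\end{proposition}

\begin{proof}
Let $\chi_j$ be as in (F3). Since $\nu_3$ is a bounded Jacobi field which vanishes on $\partial\Si$,
\[
Q(|\nu_3|\chi_j)=Q(\nu_3\chi_j)=\int_\Si\nu_3^2|\nabla\chi_j|^2\to0 .
\]
The form $Q$ is non-negative. So the Cauchy--Schwarz inequality shows that its bilinear form satisfies $Q(|\nu_3|,\phi)=0$ for all $\phi\in C_c^\infty(\oS)$. Thus $|\nu_3|$ is a Jacobi field on $\oS$. By the strong maximum principle it is positive or identically zero. In the second case $e_3$ is tangent to $\Si$ and $A(e_3,\cdot)=0$. As $A$ is trace-free, $A=0$. Then $X$ is a local isometry from the complete surface $\hS$ to a plane, hence an isometry, and $\Si$ is a half-plane.
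\end{proof}

\begin{corollary}[Bernstein theorem]
\label{C:bernstein}
A stable surface bounded by $L$ with $\Tw(\partial\Si)<2\pi$ is a half-plane.
\end{corollary}

\begin{proof}
By Theorem \ref{T:parabolic}, $\hS$ is parabolic. Suppose that $\Si$ is not a half-plane. By Proposition \ref{P:sign}, $|G|=1$ only on $L$; in particular $G$ is not constant. By \eqref{E:twist}, $G$ omits a closed arc of the unit circle. The complement of this arc in the Riemann sphere is conformally a disk. So $\hS$ carries a non-constant bounded holomorphic function, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Graphical structure}
\label{S:graph}

Throughout this section, $\Si$ is a stable surface bounded by $L$ with no transverse self-intersections, $\hS$ is parabolic, and $\nu_3>0$ on $\oS$. Let $\Pi=(x_1,x_2)$ and $r=|\Pi|$. Then $\Pi$ is a local diffeomorphism on $\oS$. We will show that $\oS$ is a graph over a sector.

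\begin{lemma}
\label{L:gradient}
On $\oS$ we have $r>0$ and
\begin{equation}
\label{E:harnack}
|\nabla\nu_3|+|A|\leq\frac{C\nu_3}{r}.
\end{equation}
Consequently, for every tangent vector $e$,
\begin{equation}
\label{E:lipschitz}
|d\nu(e)|\leq\frac Cr\,|d\Pi(e)| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $X(p)=X(q)$ with $p\in\oS$ and $q\in\partial\Si$. The tangent plane at $q$ contains $L$, and the one at $p$ does not. So the sheets of $\hS$ through $p$ and $q$ cross transversally along a curve which is transverse to $L$. This gives a transverse self-intersection of $\oS$. Hence $r>0$.

Since $\dist_\Si(\cdot,\partial\Si)\geq r$, (F1) gives $|A|\leq C/r$. Thus each point has a neighborhood of size $cr$ which is a graph with uniformly bounded geometry at that scale. The Harnack inequality and interior estimates for the positive Jacobi field $\nu_3$ give $|\nabla\nu_3|\leq C\nu_3/r$. As $A$ is trace-free, $|\nabla\nu_3|^2=\frac12|A|^2(1-\nu_3^2)$. This proves \eqref{E:harnack} where $\nu_3\leq\frac12$, and elsewhere it follows from $|A|\leq C/r$. Finally, $|d\Pi(e)|\geq\nu_3|e|$, which gives \eqref{E:lipschitz}.
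\end{proof}

The next lemma says that $\Si$ can escape vertically only over lines through the origin.

\begin{lemma}
\label{L:divergence}
Let $\gamma:[0,1)\to\oS$ be a locally Lipschitz path which has no limit in $\oS$. Suppose that $\Pi\circ\gamma$ has finite length and converges to a point $x^*\neq0$. Then $|x_3(\gamma(\tau))|\to\infty$ as $\tau\to1$. Moreover, for $\tau$ close to $1$, the point $\Pi(\gamma(\tau))$ does not lie on the line through $0$ and $x^*$.
\end{lemma}

\begin{proof}
Since $\Pi$ is a local diffeomorphism, $\gamma$ would converge to any of its accumulation points in $\oS$. It cannot accumulate on $\partial\Si$, as $x^*\neq0$. So $\gamma$ leaves every compact subset of $\Si$. By \eqref{E:lipschitz}, $\nu(\gamma(\tau))$ has a limit $\nu^*$. This vector is horizontal, for otherwise $\gamma$ would have finite length.

Let $\ell\subset\R^2$ be the line through $x^*$ orthogonal to $\nu^*$. Choose Euclidean coordinates $(s,y)$ on $\R^2$ centered at $x^*$ with $\ell=\{y=0\}$, and regard them also as functions on $\Si$. Let $\Lambda\subset\R$ be the largest open interval containing $0$ on which $(s,0)$ is not the origin of $\R^2$.

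\vspace{0.5em}
{\bf Step 1:} \textit{The surface is asymptotic to $\ell\times\R$ from one side.}

Let $h_\tau$ be the level curve of $x_3$ through $\gamma(\tau)$. By \eqref{E:harnack}, over a bounded length of $h_\tau$ on which $r$ is bounded below, $\nu_3$ and $|A|$ are at most $C\nu_3(\gamma(\tau))$, and this tends to zero. Hence, as $\tau\to1$, the curves $\Pi\circ h_\tau$ converge to $\ell$ in $C^1$ over compact subintervals of $\Lambda$, and $\nu\to\nu^*$ uniformly along them.

Let $\sigma(\tau)$ be the point of this piece of $h_\tau$ at which $s=0$. It depends continuously on $\tau$, so it moves in one component $\sigma_0$ of the curve $\{s=0\}\subset\oS$. On $\sigma_0$ the function $y$ is strictly monotone, because $\Pi$ is a local diffeomorphism. The point $\sigma(\tau)$ leaves every compact set, so it sweeps out one end of $\sigma_0$. Along this end $y\to0$ and $\nu\to\nu^*$. So $x_3$ is a coordinate on this end, with $|dy|\leq|dx_3|$. Completeness now gives $|x_3|\to\infty$. Since $x_3(\gamma(\tau))=x_3(\sigma(\tau))$, the first assertion is proved. We may assume that $x_3\to+\infty$; the other case is symmetric.

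Take the level curves of $x_3$ through the points of this end. They give an open piece $\Phi(s,x_3)$ of $\oS$ which is a graph
\[
y=\varphi(s,x_3).
\]
For each compact interval $\Lambda'\subset\Lambda$ it is defined for $s\in\Lambda'$ and all large $x_3$, and $\varphi\to0$, $\nu\to\nu^*$ uniformly on $\Lambda'$ as $x_3\to\infty$. Since $\nu_3\neq0$, the derivative $\partial\varphi/\partial x_3$ never vanishes. After replacing $y$ by $-y$ if necessary, it is negative, and so $\varphi>0$. The tail of $\gamma$ lies in this graph. Thus $\Pi(\gamma(\tau))\notin\ell$ for $\tau$ close to $1$.

\vspace{0.5em}
{\bf Step 2:} \textit{The line $\ell$ passes through the origin.}

Suppose that $\ell$ has distance $2d_0>0$ from the origin, so that $\Lambda=\R$. Let $\delta\in(0,d_0)$ be small. For $s_0\in\R$, let $\sigma_{s_0}$ be the component of $\{s=s_0,\ y<\delta\}\subset\oS$ which contains $\Phi(s_0,x_3)$ for large $x_3$. On this curve $y$ is strictly monotone and decreases to $0$ at one end. So $0<y<\delta$ and $r\geq d_0$ on it. By \eqref{E:lipschitz} we have $|\nu-\nu^*|\leq C\delta/d_0\leq\frac12$ there, if $\delta$ is small enough. Hence $x_3$ is a coordinate on $\sigma_{s_0}$, the function $y$ decreases as $x_3$ increases, and $|dy|\leq2|dx_3|$.

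Let $\mathcal C$ be the union of the curves $\sigma_{s_0}$. They are integral curves of the lift of $\partial_y$ issuing from an open set, so $\mathcal C$ is open. We claim that $\mathcal C$ is also closed in $\{y<\delta\}$. Let $p_j\in\sigma_{s_j}$ converge to a point $p$ with $y(p)<\delta$, and fix a height $\zeta$ which is sufficiently large. The arcs of $\sigma_{s_j}$ from $p_j$ to $\Phi(s_j,\zeta)$ have bounded length. By completeness, a subsequence converges to an arc from $p$ to $\Phi(s(p),\zeta)$ on which $s=s(p)$, $y\leq y(p)$ and $r\geq d_0$. Thus $p\in\sigma_{s(p)}$, as claimed.

The function $y$ is harmonic. It follows that the function equal to $\delta-y$ on $\mathcal C$ and to $0$ on $\hS\setminus\mathcal C$ is continuous and subharmonic. It is bounded and not constant, which contradicts parabolicity. So $\ell$ is the line through $0$ and $x^*$, and Step 1 gives the second assertion.
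\end{proof}

For an open interval $I\subset\R$, let $S_I=\{(r,\theta):r>0,\ \theta\in I\}$ with the flat metric $dr^2+r^2d\theta^2$. It is a sector in the universal cover of $\R^2\setminus\{0\}$.

\begin{proposition}
\label{P:sector}
There are an open interval $I$, a solution $u$ of the minimal surface equation on $S_I$, and a covering map $\Psi:S_I\to\oS$ such that
\[
X(\Psi(r,\theta))=(r\cos\theta,\,r\sin\theta,\,u(r,\theta)).
\]
Either $\Psi$ is a diffeomorphism, or $I=\R$ and $u$ has period $2\pi k$ in $\theta$ for some integer $k\geq1$. If $\theta_0$ is a finite endpoint of $I$ and $r_0>0$, then $|u|\to\infty$ as $(r,\theta)\to(r_0,\theta_0)$.
\end{proposition}

\begin{proof}
Lift the vector field $r\partial_r$ to $\oS$ by $\Pi$. An integral curve which cannot be continued past a finite time would project to a radial segment ending at a point $x^*\neq0$. This is excluded by Lemma \ref{L:divergence}. So the lifted field is complete, and its flow identifies $\oS$ with $(0,\infty)\times\{r=1\}$. The curve $\{r=1\}\subset\oS$ is therefore connected, and $\theta$ is a local coordinate on it. It is either an interval or a circle which covers the unit circle $k$ times. This gives $I$, $u$ and $\Psi$.

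Suppose that $u$ is bounded along a sequence converging to $(r_0,\theta_0)$. A subsequence lies on a path of finite length in $S_I$ which converges to $(r_0,\theta_0)$. As $\Psi$ is a diffeomorphism in this case, the image path has no limit in $\oS$. This contradicts Lemma \ref{L:divergence}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T:main}}
\label{S:proof}

In this section, we complete the classification. The converse statement and the uniqueness of $\ka$ were treated in section \ref{S:definitions}.

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume that the boundary is $L$ and that $\Si$ is not a half-plane. By Theorem \ref{T:parabolic} and Proposition \ref{P:sign}, the hypotheses of section \ref{S:graph} hold. Let $I$, $u$ and $\Psi$ be given by Proposition \ref{P:sector}, and let $|I|$ be the length of $I$.

\vspace{0.5em}
{\bf Step 1:} \textit{If $|I|>2\pi$, then $\Si$ is periodic.}

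On the non-empty sector $S'=S_{I\cap(I-2\pi)}$, consider the two solutions $u_1=u$ and $u_2(r,\theta)=u(r,\theta+2\pi)$, and let $w=u_2-u_1$. The function $w$ solves a linear elliptic equation without zeroth order term. If it vanishes somewhere but not identically, then it has a zero at which $\nabla w\neq0$. This would be a transverse self-intersection. So either $w\equiv0$ or $w$ has no zeros. At a finite edge of $S'$ exactly one of $u_1,u_2$ diverges, so $|w|\to\infty$ there.

We claim that $w$ is constant. After exchanging $u_1$ and $u_2$ if necessary, we may assume that $w>0$. Let $\omega_i=\sqrt{1+|\nabla u_i|^2}$ and $Y_i=\nabla u_i/\omega_i$, and let $\nu^i=(-Y_i,1/\omega_i)$ be the upward normals. Then $Y=Y_2-Y_1$ satisfies
\[
\Div Y=0,\qquad \langle Y,\nabla w\rangle=\tfrac12(\omega_1+\omega_2)\,|\nu^2-\nu^1|^2\geq|Y|^2 .
\]
Let $\chi$ be a compactly supported Lipschitz function on $S_{\R}$. For $j>1$ put $\beta=\big(\frac1{1+w}-\frac1j\big)_+$. Then $\chi^2\beta$ has compact support in $S'$. Testing $\Div Y=0$ against it gives
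\[
\int_{\{\beta>0\}}\frac{\chi^2|Y|^2}{(1+w)^2}\leq2\int_{S'}\chi\beta\,\langle Y,\nabla\chi\rangle\leq2\int_{\{\beta>0\}}\frac{|\chi||Y|}{1+w}\,|\nabla\chi| .
\]
Using the Cauchy--Schwarz inequality and letting $j\to\infty$, we obtain
\[
\int_{S'}\frac{\chi^2|Y|^2}{(1+w)^2}\leq4\int_{S_\R}|\nabla\chi|^2 .
\]
The coordinates $(\log r,\theta)$ identify $S_\R$ conformally with the plane, which is parabolic. Hence $Y=0$, so $\nabla w=0$, and the claim follows.

In particular $S'$ has no finite edge, so $I=\R$. If $w\equiv0$, then $u$ descends to a solution on $\R^2\setminus\{0\}$. By Bers' theorem \cite{Be51} it extends smoothly across the origin. This is impossible, since the closure of $X(\oS)$ contains all of $L$. Thus $w$ is a non-zero constant, and $\Psi$ is a diffeomorphism. The map $(r,\theta)\mapsto(r,\theta+2\pi)$ is an orientation preserving isometry of $\oS$. It extends to an isometry $\tau$ of $\Si$ with $X\circ\tau=X+we_3$.

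\vspace{0.5em}
{\bf Step 2:} \textit{Normalization.}

Whatever the length of $I$, we now know that $\Psi$ is a diffeomorphism. So $\hS$ is simply connected. Being parabolic, it can be identified with $\C$ in such a way that $\iota(z)=\bar z$ and $\Si=\{z=a+ib:\ b\geq0\}$. We have $|G|<1$ for $b>0$ and $|G|=1$ for $b=0$. By the Hopf lemma, $\arg G$ is strictly monotone on the real axis. The angle $\theta$ on $\oS$ extends continuously to $\partial\Si$ as the angle of the conormal $\eta$, so \eqref{E:twist} applies to it. Finally, $dh=f(z)\,dz$ for an entire function $f$ which is real on the real axis.

\vspace{0.5em}
{\bf Step 3:} \textit{If $|I|>2\pi$, then $\Si$ is similar to some $\cT_\ka$.}

The isometry $\tau$ extends to an automorphism of $\C$ which preserves the upper half-plane and has no real fixed point. So it is a real translation, and we scale $z$ so that its period is $2\pi$. Then $G$ and $f$ are functions of $\zeta=e^{iz}$. As such, $G$ is bounded on the punctured unit disk, so it extends across $\zeta=0$. It has modulus one on the unit circle. Since $\theta\circ\tau=\theta+2\pi$, it has degree one there. After a real translation of $z$ and a rotation about $L$,
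\[
G=\frac{\zeta+c}{1+c\zeta}\qquad\text{for some }c\in[0,1).
\]
By (F4), the zeros of $f$ in $\C\setminus\{0\}$ are simple zeros at $-c$ and $-1/c$ if $c>0$, and there are none if $c=0$. Near $\zeta=0$ the line element is at most $C|f||\zeta|^{-2}|d\zeta|$, and the metric is complete. By (F4), $f$ has at most a pole at $\zeta=0$, and by symmetry at most a pole at $\infty$. Hence
\[
f=\lambda\,\zeta^{k-1}(\zeta+c)(1+c\zeta)=\lambda\,\zeta^k\,(1+c^2+2c\cos z)
\]
for some integer $k$ and constant $\lambda\neq0$. Since $f$ is real on the unit circle, $k=0$ and $\lambda$ is real. Formula \eqref{E:weierstrass} now gives
\[
\frac X\lambda=\Big((1-c^2)\sin a\sinh b,\ -(1+c^2)\cos a\sinh b-2cb,\ (1+c^2)a+2c\sin a\cosh b\Big).
\]
This is similar to $\cT_\ka$ with $\ka=2c/(1+c^2)$.

\vspace{0.5em}
{\bf Step 4:} \textit{If $|I|\leq2\pi$, then $\Si$ is similar to $\cE$.}

The boundary values of $\theta$ are monotone and lie in $\overline I$. So the total variation of $\arg G$ on the real axis is at most $2\pi$. The function $G$ is an inner function of the upper half-plane which is holomorphic across the real axis. It is therefore a unimodular constant times $e^{i\alpha z}$ times a Blaschke product, with $\alpha\geq0$. If $z_j$ are its zeros, then on the real axis
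\[
\frac{d}{da}\arg G=\alpha+\sum_j\frac{2\im z_j}{|a-z_j|^2}.
\]
Each term of the sum has integral $2\pi$, and $G$ is not constant. Hence $\alpha=0$ and there is exactly one zero. After a real affine change of $z$ and a rotation about $L$,
\[
G=\frac{z-i}{z+i}.
\]
The zeros of $f$ are simple and lie at $\pm i$. For $|z|\geq2$ the line element is at most $C|f||dz|$. By completeness and (F4), $f$ is a polynomial, so $f=\lambda(z^2+1)$ with $\lambda$ real. Formula \eqref{E:weierstrass} gives
\[
\frac X\lambda=\Big(-2ab,\ b+\tfrac13b^3-a^2b,\ a+\tfrac13a^3-ab^2\Big),
\]
which is congruent to $\cE$. This completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curvature estimates}
\label{S:estimates}

Finally, we deduce Theorems \ref{T:estimate} and \ref{T:models} from a single blow-up argument.

\begin{proof}[Proof of Theorems \ref{T:estimate} and \ref{T:models}]
Let $\Si_j$ be immersed two-sided stable minimal surfaces which are admissible for $(U,N,\Gamma)$. Let $x_j$ maximize $d\,|A^{\Si_j}|$ on $\Si_j$, and suppose that these maxima tend to infinity. Such a sequence is given in Theorem \ref{T:models}, and one exists if Theorem \ref{T:estimate} is false.

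\vspace{0.5em}
{\bf Step 1:} \textit{The limit surface.}

Put $\lambda_j=|A^{\Si_j}|(x_j)$. Then $\lambda_jd(x_j)\to\infty$, and $|A^{\Si_j}|\leq2\lambda_j$ within distance $d(x_j)/2$ of $x_j$. Multiply all distances by $\lambda_j$. After passing to a subsequence, the ambient manifolds converge smoothly to $\R^3$. The surface $N$ converges to a plane or disappears, and $\Gamma$ converges to a line or disappears. Since $N\cap\overline U$ and $\Gamma\cap\overline U$ are disjoint compact sets, at least one of them disappears. By (F5), a subsequence of $(\Si_j,x_j)$ converges to a complete, connected, two-sided stable minimal surface $\Si_\infty$ in $\R^3$ with $|A|\leq2$, and with $|A|=1$ at the base point.

\vspace{0.5em}
{\bf Step 2:} \textit{The limit has a fixed boundary.}

If $\Si_\infty$ has no boundary, then it is flat by the stable Bernstein theorem \cite{dCP79, FCS80, Po81}. If it has free boundary on a plane, then we double it across its boundary, as in \cite[Lemma 2.6]{GLZ}. The double is stable, as one sees by splitting a test function into its even and odd parts. So $\Si_\infty$ is flat in this case too. Both cases contradict $|A|=1$.

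Hence $\Si_\infty$ has a non-empty fixed boundary on the limit line. The fixed boundary of $\Si_j$ is mapped diffeomorphically onto $\Gamma\cap U$, and $\Gamma$ is embedded. So any two of its points at bounded rescaled distance from $x_j$ are joined by a boundary arc of bounded rescaled length. It follows that $\partial\Si_\infty$ is connected and is mapped diffeomorphically onto the line. After a rigid motion, $\Si_\infty$ is a non-flat stable surface bounded by $L$.

\vspace{0.5em}
{\bf Step 3:} \textit{Conclusion.}

Twist is invariant under scaling. Every compact arc of $\partial\Si_\infty$ is a limit of boundary arcs whose lengths before rescaling tend to zero. Under the hypothesis of Theorem \ref{T:estimate} we therefore have $\Tw(\partial\Si_\infty)\leq2\pi-\varepsilon$. This contradicts Corollary \ref{C:bernstein} and proves Theorem \ref{T:estimate}.

Now suppose that the $\Si_j$ are embedded and have uniformly bounded genus. A transverse self-intersection of the interior of $\Si_\infty$ would persist in $\Si_j$ for large $j$, so there is none. Every compact subdomain of $\Si_\infty$ embeds in $\Si_j$ for large $j$, so $\Si_\infty$ has finite genus. Its curvature is bounded. By case (ii) of Theorem \ref{T:main}, it is similar to $\cE$ or to some $\cT_\ka$. This proves Theorem \ref{T:models}.
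\end{proof}

\begin{thebibliography}{99}

\bibitem{BCN97} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 69--94.

\bibitem{Be51} L. Bers, \emph{Isolated singularities of minimal surfaces}, Ann. of Math. (2) \textbf{53} (1951), 364--386.

\bibitem{CM02} T. H. Colding and W. P. Minicozzi II, \emph{Estimates for parametric elliptic integrands}, Int. Math. Res. Not. (2002), no. 6, 291--297.

\bibitem{CK91} P. Collin and R. Krust, \emph{Le probl\`eme de Dirichlet pour l'\'equation des surfaces minimales sur des domaines non born\'es}, Bull. Soc. Math. France \textbf{119} (1991), 443--462.

\bibitem{dCP79} M. do Carmo and C. K. Peng, \emph{Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. (N.S.) \textbf{1} (1979), 903--906.

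\bibitem{FC85} D. Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. \textbf{82} (1985), 121--132.

\bibitem{FCS80} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{Gr99} A. Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. (N.S.) \textbf{36} (1999), 135--249.

\bibitem{GLZ} Q. Guang, M. M.-C. Li and X. Zhou, \emph{Curvature estimates for stable free boundary minimal hypersurfaces}, J. Reine Angew. Math. \textbf{759} (2020), 245--264; arXiv:1611.02605.

\bibitem{HRS08} L. Hauswirth, H. Rosenberg and J. Spruck, \emph{On complete mean curvature $\frac12$ surfaces in $\mathbb H^2\times\R$}, Comm. Anal. Geom. \textbf{16} (2008), 989--1005.

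\bibitem{HLW26} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{HS23} H. Hong and A. B. Saturnino, \emph{Capillary surfaces: stability, index and curvature estimates}, J. Reine Angew. Math. \textbf{803} (2023), 233--265.

\bibitem{JS66} H. Jenkins and J. Serrin, \emph{Variational problems of minimal surface type. II. Boundary value problems for the minimal surface equation}, Arch. Rational Mech. Anal. \textbf{21} (1966), 321--342.

\bibitem{LZZ25} C. Li, X. Zhou and J. J. Zhu, \emph{Min-max theory for capillary surfaces}, J. Reine Angew. Math. \textbf{818} (2025).

\bibitem{MPR08} W. H. Meeks III, J. P\'erez and A. Ros, \emph{Stable constant mean curvature surfaces}, Handbook of Geometric Analysis, No. 1, International Press, 2008, 301--380.

\bibitem{MR05} W. H. Meeks III and H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. (2) \textbf{161} (2005), 727--758.

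\bibitem{Os86} R. Osserman, \emph{A survey of minimal surfaces}, second edition, Dover, New York, 1986.

\bibitem{Pe07} J. P\'erez, \emph{Stable embedded minimal surfaces bounded by a straight line}, Calc. Var. Partial Differential Equations \textbf{29} (2007), 267--279.

\bibitem{Po81} A. V. Pogorelov, \emph{On the stability of minimal surfaces}, Dokl. Akad. Nauk SSSR \textbf{260} (1981), 293--295.

\bibitem{Sc83} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. \textbf{103}, Princeton Univ. Press, 1983, 111--126.

\bibitem{Th23} G. Thomsen, \emph{\"Uber Affinminimalfl\"achen, die gleichzeitig Minimalfl\"achen sind}, Abh. Math. Sem. Univ. Hamburg \textbf{2} (1923), 71--73.

\bibitem{Wh96} B. White, \emph{Half of Enneper's surface minimizes area}, Geometric Analysis and the Calculus of Variations, International Press, 1996, 361--367.

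\end{thebibliography}

\end{document}
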